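\documentclass[11pt]{amsart}

\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\IT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[A uniform gap for normalized eigenvalues]{A uniform gap for normalized eigenvalues under attaching handles and cross caps}
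\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that attaching a handle or a cross cap to a closed surface raises the supremum of the $k$-th Laplace eigenvalue normalized by area by at least a universal constant, which depends neither on the surface nor on $k$.
The increase was known to be positive for $k=1$, and for handles on orientable surfaces, but with no lower bound.
The proof uses an explicit local surgery that improves the normalized $k$-th eigenvalue of every Riemannian surface.
As an application, the conformal classes maximizing the first eigenvalue stay in a thick part of moduli space, uniformly in the genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed, connected Riemannian surface, orientable or not, and let
$$
0=\lambda_0(\Sigma,g)<\lambda_1(\Sigma,g)\leq\lambda_2(\Sigma,g)\leq\dots
$$
be the eigenvalues of its positive Laplacian $\Delta$, repeated according to multiplicity. For a conformal class $\cC$ we put
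$$
\Lambda_k(\Sigma,\cC)=\sup_{g\in\cC}\lambda_k(\Sigma,g)\area(\Sigma,g),
\qquad
\Lambda_k(\Sigma)=\sup_{\cC}\Lambda_k(\Sigma,\cC).
$$
These numbers are finite \cite{YY,korevaar}. This article is about the following question.

\medskip
\emph{By how much does $\Lambda_k(\Sigma)$ grow when a handle or a cross cap is attached to $\Sigma$?}
\medskip

The interest in this question comes from the existence problem for maximizing metrics. By Petrides \cite{P1} and Matthiesen--Siffert \cite{MS1}, $\Lambda_1$ is attained on every surface provided that it grows strictly under both operations. The non-strict inequality goes back to Colbois and El Soufi \cite{CES}.

In \cite{MS}, Matthiesen and Siffert attach collapsing flat cylinders and M\"obius bands. They prove that $\lambda_1\cdot\area$ increases if all first eigenfunctions $\phi$ satisfy $\phi(x_0)=0$, or $\phi(x_0)+\phi(x_1)=0$, at the attaching points. They also show that it decreases, in the critical range of parameters, when these conditions fail. The construction proposed in \cite{MS3} to remove the conditions contains a gap, see \cite{P3,KPS}.

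Strict monotonicity was later proved by contradiction, with a method that originates in the work of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}. Petrides \cite{P3} treated handles on orientable surfaces, also for higher eigenvalues. Karpukhin, Petrides and Stern \cite{KPS} proved
\begin{equation}\label{eq_kps}
\Lambda_1(\Sigma\#\RP^2)>\Lambda_1(\Sigma),\qquad \Lambda_1(\Sigma\#\IT^2)>\Lambda_1(\Sigma)
\end{equation}
for every closed surface, and left open the case of cross caps for higher eigenvalues. To our knowledge these are the strongest results so far. They give no lower bound for the size of the increase.

We prove such a bound, uniformly in $\Sigma$ and $k$. Let us first describe the surfaces that we use.

\subsection{Attaching a cross cap or a handle}\label{sec_attach}

Throughout, $N$ is one of the two surfaces
$$
\RP^2=(\IC\cup\{\infty\})/(\zeta\sim-1/\bar\zeta),\qquad \IT^2=\IC/(3\IZ+3i\IZ),
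$$
with its standard conformal class. In both cases $\{|\zeta|<1\}$ is a conformal chart. We write $N_r=N\setminus\{|\zeta|<r\}$, where $r\in(0,1/2)$ is a universal constant that is fixed in Lemma \ref{lem_energy}.

Let $B_s=\{|z|<s\}\subset\IC$, where $z=x+iy$. A \emph{conformal disk} in $(\Sigma,\cC)$ is a smooth conformal embedding of $\overline B_1$, and we identify it with its image. Given a conformal disk and $\eps\in(0,1)$, we define
$$
\Sigma_\eps=(\Sigma\setminus B_\eps)\cup N_r,
$$
where $z=\eps e^{i\theta}$ is glued to $\zeta=re^{i\theta}$. The formula $z=\eps r/\bar\zeta$ continues the coordinate $z$ across the seam. Hence $\Sigma_\eps$ carries a smooth conformal class $\cC_\eps$, and it is diffeomorphic to $\Sigma\#N$.

\subsection{Main results}

A constant is called \emph{universal} if it depends on no data at all.

\begin{theorem}\label{main_1}
There is a universal constant $c_0>0$ such that
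$$
\Lambda_k(\Sigma\#\RP^2)\geq\Lambda_k(\Sigma)+c_0
\qquad\text{and}\qquad
\Lambda_k(\Sigma\#\IT^2)\geq\Lambda_k(\Sigma)+c_0
$$
for every closed surface $\Sigma$ and every $k\geq1$.
\end{theorem}

\begin{rem}
For the orientable surface $\Sigma_\gamma$ of genus $\gamma$, Yang and Yau \cite{YY} proved that $\Lambda_1(\Sigma_\gamma)\leq8\pi(\gamma+1)$. So $c_0$ cannot be replaced by a quantity that tends to infinity with the genus, and in this sense the order of the bound is optimal. The constant produced by the proof is very small, and we have not computed it. The known linear growth of $\Lambda_1(\Sigma_\gamma)$, which we use, controls only the average of the increments and not a single one.
\end{rem}

Theorem \ref{main_1} comes from a construction that applies to every metric, at every point.

\begin{theorem}\label{main_2}
Let $(\Sigma,g)$ be a closed Riemannian surface, $k\geq1$, and $U\subset\Sigma$ a non-empty open set. Then there is a smooth metric $g'$ on $\Sigma\#N$, with the connected sum performed in $U$, that agrees with $g$ outside $U$ and satisfies
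$$
\lambda_k(\Sigma\#N,g')\area(\Sigma\#N,g')>\lambda_k(\Sigma,g)\area(\Sigma,g).
$$
If $U$ contains a conformal disk in which $\lambda_k(\Sigma,g)\,g=V|dz|^2$ with $0<\delta\leq V\leq1$, then the difference can be made at least $c(\delta)$, where $c(\delta)>0$ depends only on $\delta$.
\end{theorem}

In contrast with \cite{MS}, nothing is assumed about the eigenfunctions. In contrast with \cite{KKMS,P3,KPS}, the metric $g'$ is written down explicitly.

The uniformity in Theorem \ref{main_1} has a geometric consequence that does not follow from \eqref{eq_kps} alone. We write $\chi$ for the Euler characteristic and $\sys$ for the length of a shortest closed geodesic.

\begin{theorem}\label{main_3}
There is a universal constant $C_0$ such that
$$
\Lambda_1(\Sigma,[g_0])\leq\Lambda_1(\Sigma)-c_0+C_0\sys(g_0)
$$
for every closed hyperbolic surface $(\Sigma,g_0)$. In particular, if $\chi(\Sigma)<0$, then the hyperbolic metric conformal to a metric attaining $\Lambda_1(\Sigma)$ has systole at least $c_0/C_0$.
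\end{theorem}

We also obtain an existence criterion for all eigenvalues. Put $\Lambda_1^\flat(\Sigma)=0$, and for $k\geq2$ put
$$
\Lambda_k^\flat(\Sigma)=\max\{\Lambda_i(\Sigma')+\Lambda_j(\Sigma'')\ :\ \Sigma\cong\Sigma'\#\Sigma'',\ i+j=k,\ i,j\geq1\},
$$
where spheres are allowed as summands.

\begin{cor}\label{cor_exist}
If $\Lambda_k(\Sigma)>\Lambda_k^\flat(\Sigma)$, then $\Lambda_k(\Sigma)$ is attained by a metric that is smooth except for finitely many conical singularities.
\end{cor}

For $k=1$ this is the existence theorem of \cite{P3,KPS}, and for orientable surfaces it follows from \cite{P2,P3}. The new case is that of non-orientable surfaces and $k\geq2$.

\subsection{Main problems and ideas}

An expansion of eigenvalues in $\eps$ is valid only in a range that depends on the distance from $\lambda_k$ to the neighboring eigenvalues, and we have no control on this distance. We therefore never expand an eigenvalue. Instead we regard $V=\lambda_k\,dA_g/dx\,dy$ as a potential, and we increase its total mass without increasing the number of negative eigenvalues of $\Delta-V$. This can be checked inside a single disk, one boundary value at a time. The rest of the surface, and $k$, play no role.

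Let $h$ solve $\Delta h=Vh$ in the disk. Inserting $N_r$ at scale $\eps$ raises the energy by a multiple of $\eps^2|\nabla h(0)|^2$, up to small errors. This gain vanishes for some $h$, so it cannot simply be traded for a positive potential. However,
\begin{equation}\label{eq_idea}
|\nabla h|^2=Vh^2-\tfrac12\Delta(h^2).
\end{equation}
Thus, for a bump function $\varphi$ of integral one, the gain pays for the \emph{sign-changing} potential $\varphi V-\frac12\Delta\varphi$, whose total mass is positive. A small part of this mass is spent on absorbing the errors.

Two ideas here come from earlier work. That a long M\"obius band raises the energy of odd Fourier modes, and lowers that of even modes only slightly, is a key point of \cite{KPS}. The contradiction in \cite{P3,KPS} comes from the identity $|\nabla\Phi|^2=\lambda$ for sphere-valued eigenmaps, which is \eqref{eq_idea} summed over the components. Our potential is an explicit, local and dual form of that argument.

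To make the gain uniform we need a conformal disk on which $V$ is bounded above and below by universal constants. We find it for conformally maximal metrics. Their mass is at least a multiple of $k+|\chi(\Sigma)|$, which is too much to be spread thinly, and the harmonic map equation turns a lower bound at one point into a lower bound on a disk.

\smallskip

\textbf{Outline.}
Section \ref{sec_index} fixes the notation and states the results that we quote. Section \ref{sec_energy} contains the energy estimate on $N_r$, and Section \ref{sec_potential} the construction of the new potential. In Section \ref{sec_disk} we find the disk. The main results are proved in Section \ref{sec_proofs}. Two auxiliary lemmas are proved in the appendices.

\section{Potentials and their index}\label{sec_index}

The letter $C$ denotes universal constants that may change from line to line. We write $E_\Omega(u)=\int_\Omega|\nabla u|^2$ for the Dirichlet energy, which is conformally invariant, and omit $\Omega$ when it is the whole domain of $u$.

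A \emph{potential} on $(\Sigma,\cC)$ is a smooth density $\omega$ of arbitrary sign. In conformal coordinates we write $\omega=V\,dx\,dy$. Let
$$
Q_\omega(u)=E(u)-\int_\Sigma u^2\,\omega,\qquad u\in W^{1,2}(\Sigma),
$$
and let $\ind(\omega)$ be the largest dimension of a subspace on which $Q_\omega$ is negative definite. For $g\in\cC$ and $\lambda>0$, the min-max principle gives
\begin{equation}\label{eq_minmax}
\ind(\lambda\,dA_g)\leq k\quad\Longleftrightarrow\quad\lambda_k(\Sigma,g)\geq\lambda.
\end{equation}
We compare indices as follows. Let $\omega'$ be a potential on a second surface $\Sigma'$, and let $T\colon W^{1,2}(\Sigma')\to W^{1,2}(\Sigma)$ be linear. Then
\begin{equation}\label{eq_compare}
Q_\omega(Tu)\leq Q_{\omega'}(u)\ \text{ for all }u\quad\Longrightarrow\quad\ind(\omega')\leq\ind(\omega),
\end{equation}
because $T$ is injective on any subspace where $Q_{\omega'}$ is negative definite. For smooth $f$, integration by parts gives
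\begin{equation}\label{eq_product}
Q_\omega(fu)=\int_\Sigma f^2|\nabla u|^2-\int_\Sigma u^2\,\big(f^2\omega-f\Delta f\,dA\big).
\end{equation}

The next lemma is due to Grigor'yan, Nadirashvili and Sire \cite{GNS}, see also \cite[Section 2]{KNPP}. Appendix \ref{app_gns} contains a short proof. Note that $\Lambda_0=0$.

\begin{lemma}\label{lem_gns}
If $k\geq0$ and $\ind(\omega)\leq k$, then $\int_\Sigma\omega\leq\Lambda_k(\Sigma,\cC)$.
\end{lemma}

We use three further results without proof.

\begin{theorem}[\cite{CES}]\label{thm_ces}
For all $(\Sigma,\cC)$ and $k\geq1$ we have $\Lambda_k(\Sigma,\cC)\geq\Lambda_{k-1}(\Sigma,\cC)+8\pi$.
\end{theorem}

\begin{theorem}[\cite{P1,P2,NS1,NS2,KNPP}]\label{thm_conf}
Assume that $k=1$ or that $\Lambda_k(\Sigma,\cC)>\Lambda_{k-1}(\Sigma,\cC)+8\pi$. Then there is a smooth harmonic map $\Phi\colon(\Sigma,\cC)\to\Sph^n$, for some $n$, such that the metric $|\nabla\Phi|_g^2\,g$, $g\in\cC$, has at most finitely many conical singularities, has $\lambda_k=1$, and attains $\Lambda_k(\Sigma,\cC)$. In particular, $\omega=|\nabla\Phi|^2dA$ satisfies $\ind(\omega)\leq k$ and $\int_\Sigma\omega=\Lambda_k(\Sigma,\cC)$.
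\end{theorem}

Here harmonicity means that $\Delta\Phi=|\nabla\Phi|^2\Phi$.

\begin{theorem}[\cite{BM}, see also \cite{mirzakhani}]\label{thm_bm}
There is a universal $c>0$ such that for every sufficiently large $\gamma$ some closed orientable hyperbolic surface of genus $\gamma$ has $\lambda_1\geq c$.
\end{theorem}

\section{The energy of cross caps and handles}\label{sec_energy}

For a function $f=a_0+\sum_{n\geq1}(a_n\cos n\theta+b_n\sin n\theta)$ on the circle we put
$$
[f]^2=\pi\sum_{n\geq1}n(a_n^2+b_n^2),
$$
and we denote the associated bilinear form by $\langle\cdot,\cdot\rangle$. This is the energy of the harmonic extension of $f$ to a disk of any radius. The following lemma says that $N_r$ has more energy than a disk if the boundary values are almost linear.

\begin{lemma}\label{lem_energy}
There are universal constants $r\in(0,1/2)$ and $a\in(0,1)$ with the following property. If $u\in W^{1,2}(N_r)$ has trace $f(\theta)=u(re^{i\theta})$ and $\ell$ is a linear combination of $\cos\theta$ and $\sin\theta$, then
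$$
E_{N_r}(u)\geq[f]^2+a[\ell]^2-\tfrac18[f-\ell]^2.
$$
\end{lemma}

\begin{proof}
\textsc{Step 1:} \textit{A harmonic function with a pole.}
There is a complex-valued harmonic function $F$ on $N\setminus\{0\}$ of the form
$$
F(\zeta)=\frac1\zeta-\beta\bar\zeta+R(\zeta)\qquad\text{for }0<|\zeta|<1,
$$
where $1/3\leq\beta\leq1$, and $R$ is holomorphic and vanishes to order at least three at $0$.

On $\RP^2$ take $F=1/\zeta-\bar\zeta$, which is invariant under $\zeta\mapsto-1/\bar\zeta$. On $\IT^2$ let $\mathfrak z(\zeta)=1/\zeta+O(\zeta^3)$ be the Weierstrass zeta function of the lattice. Its increments $\eta_1,\eta_2$ under translation by $3$ and $3i$ satisfy $\eta_2=-i\eta_1$, by the symmetry of the lattice, and $3i\eta_1-3\eta_2=2\pi i$, by Legendre's relation. So $\eta_1=\pi/3$, and $F=\mathfrak z(\zeta)-\frac\pi9\bar\zeta$ is doubly periodic.

\smallskip
\textsc{Step 2:} \textit{The first Fourier mode.}
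Let $r\in(0,1/2)$ be arbitrary for now. We may assume that $f$ has mean zero. Write $f=f_1+q$, where $f_1=\re(\alpha e^{-i\theta})$ with $\alpha\in\IC$, and $q$ contains only frequencies $n\geq2$. The harmonic function
$$
U=\frac{\re(\alpha F)}{r^{-1}-\beta r}
$$
on $N_r$ has trace $f_1+p$. Here $p$ comes from $R$, so it contains only frequencies $n\geq3$ and satisfies $[p]\leq Cr^4[f_1]$. By Green's formula, every $v\in W^{1,2}(N_r)$ satisfies
\begin{equation}\label{eq_green}
\int_{N_r}\nabla U\cdot\nabla v=\mu\langle f_1,v|_{\partial N_r}\rangle-\langle p,v|_{\partial N_r}\rangle,
\qquad \mu=\frac{1+\beta r^2}{1-\beta r^2}\geq1+\frac{r^2}2.
\end{equation}

Now let $v=u-U$. Its trace $q-p$ contains only frequencies $n\geq2$. On the annulus $\{r<|\zeta|<1\}$, the least energy of a function with inner boundary values $\cos n\theta$ or $\sin n\theta$ is
$$
\pi n\,\frac{1-r^{2n}}{1+r^{2n}}\geq\pi n(1-2r^{2n}).
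$$
Hence $E(v)\geq(1-2r^4)[q-p]^2$. Applying \eqref{eq_green} to $U$ and to $v$, we find
\begin{align*}
E(u)&=E(U)+2\int_{N_r}\nabla U\cdot\nabla v+E(v)\\
&\geq\mu[f_1]^2-[p]^2-2\langle p,q-p\rangle+(1-2r^4)[q-p]^2\\
&\geq[f]^2+\frac{r^2}2[f_1]^2-Cr^4[f]^2.
\end{align*}

\smallskip
\textsc{Step 3:} \textit{Choice of $r$.}
Since $[f_1-\ell]\leq[f-\ell]$, we have $[f_1]^2\geq\frac12[\ell]^2-[f-\ell]^2$. Also $[f]^2\leq2[\ell]^2+2[f-\ell]^2$. Therefore
$$
E(u)\geq[f]^2+\Big(\frac{r^2}4-Cr^4\Big)[\ell]^2-\Big(\frac{r^2}2+Cr^4\Big)[f-\ell]^2.
$$
The lemma follows with $a=r^2/8$ if $r$ is small enough.
\end{proof}

\section{Construction of the new potential}\label{sec_potential}

In this section $\Delta$ is the positive Euclidean Laplacian. We fix once and for all a function $\psi\in C_c^\infty(\{1/2<|z|<1\})$ with $\psi\geq0$ and $\int\psi=1$ that is positive on $\{5/8\leq|z|\leq7/8\}$. We write $\|h\|_\psi^2=\int\psi h^2$.

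\begin{lemma}\label{lem_interior}
Let $V$ be smooth with $0\leq V\leq1$, and let $\Delta h=Vh$ in $B_1$. Then
$$
\|h\|_{C^{1,1/2}(B_{1/2})}\leq C\|h\|_\psi.
$$
\end{lemma}

\begin{proof}
Interior estimates \cite[Chapters 8 and 9]{GT} give $|h|\leq C\|h\|_\psi$ on $\partial B_{3/4}$. The function $v=2-|z|^2$ satisfies $1\leq v\leq2$ and $\Delta v=4>Vv$. So $h/v$ obeys the maximum principle, and $|h|\leq C\|h\|_\psi$ in $B_{3/4}$. The claim follows from the interior $W^{2,4}$ estimate and the Sobolev embedding.
\end{proof}

The first Dirichlet eigenvalue of $B_1$ is larger than $4$. Hence $0\leq V\leq1$ implies
\begin{equation}\label{eq_coercive}
E(w)-\int_{B_1}Vw^2\geq\tfrac34E(w)\qquad\text{for all }w\in W_0^{1,2}(B_1).
\end{equation}
In particular, the Dirichlet problem for $\Delta h=Vh$ in $B_1$ is uniquely solvable. Let $D_\eps=(B_1\setminus B_\eps)\cup N_r$ be the disk after the surgery of Section \ref{sec_attach}.

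\begin{prop}\label{prop_local}
For every $\delta\in(0,1]$ there is $\eps=\eps(\delta)>0$ such that the following holds. Let $V\in C^\infty(\overline B_1)$ satisfy $\delta\leq V\leq1$. Then there is a smooth function $V'\geq0$ on $\overline B_1$, equal to $0$ near $\overline B_\eps$ and to $V$ near $\partial B_1$, with these two properties.
\begin{itemize}
\item[(i)] $\int_{B_1}V'\geq\int_{B_1}V+a\delta\eps^2$.
\item[(ii)] Let $u\in W^{1,2}(D_\eps)$, and let $h\in W^{1,2}(B_1)$ solve $\Delta h=Vh$ with $h=u$ on $\partial B_1$. Then
$$
E_{D_\eps}(u)-\int_{B_1\setminus B_\eps}V'u^2\geq E_{B_1}(h)-\int_{B_1}Vh^2.
$$
\end{itemize}
\end{prop}

\begin{proof}
We use two scales $\rho\in(0,1/2)$ and $\eps\in(0,\rho/4)$, which are chosen in this order at the end. Constants that depend only on $\rho$ are denoted by $C_\rho$.

\smallskip
\textsc{Step 1:} \textit{Definition of $V'$.}
Let $\varphi(z)=\rho^{-2}\psi(z/\rho)$. It has integral one and is supported in $\{\rho/2<|z|<\rho\}$. Let $\eta\in C_c^\infty(B_{2\eps})$ satisfy $0\leq\eta\leq1$ and $\eta=1$ near $\overline B_\eps$. Put $m=\int\eta V\leq4\pi\eps^2$ and
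\begin{equation}\label{eq_def_V}
W=\pi a\eps^2\big(\varphi V-\tfrac12\Delta\varphi\big)+(m\varphi-\eta V),
\qquad
V'=V+W-a\delta\eps^2\psi.
\end{equation}
The first part of $W$ is the potential suggested by \eqref{eq_idea}. The second part moves the mass out of $B_\eps$. The term containing $\psi$ will absorb the errors.

On $B_{\rho/2}$ we have $V'=(1-\eta)V$, and elsewhere $V'\geq\delta-C_\rho\eps^2$. So $V'\geq0$ if $C_\rho\eps^2\leq\delta$. Moreover,
$$
\int(V'-V)=\pi a\eps^2\int\varphi V-a\delta\eps^2\geq(\pi-1)a\delta\eps^2,
$$
which gives (i). We note that $W$ is supported in $B_\rho$ and that
\begin{equation}\label{eq_W_norms}
\|W\|_{L^{4/3}}\leq C_\rho\eps^{3/2},\qquad\|W\|_{L^2}\leq C_\rho\eps.
\end{equation}

\smallskip
\textsc{Step 2:} \textit{The gain in energy.}
Let $u$ and $h$ be as in (ii), and let $f(\theta)=u(\eps e^{i\theta})$. Define $\tilde u\in W^{1,2}(B_1)$ to be $u$ outside $B_\eps$ and the harmonic extension of $f$ inside. Then
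$$
\tilde u=h+w\qquad\text{with }w\in W_0^{1,2}(B_1).
$$
Let $\ell(\theta)=\eps\nabla h(0)\cdot(\cos\theta,\sin\theta)$, so that $[\ell]^2=\pi\eps^2|\nabla h(0)|^2$. By Lemma \ref{lem_interior},
$$
[f-\ell]^2=\int_{B_\eps}|\nabla\tilde u-\nabla h(0)|^2\leq2E(w)+C\eps^3\|h\|_\psi^2.
$$
Since $E_{B_\eps}(\tilde u)=[f]^2$, Lemma \ref{lem_energy} gives
\begin{equation}\label{eq_gain}
E_{D_\eps}(u)\geq E_{B_1}(\tilde u)+\pi a\eps^2|\nabla h(0)|^2-\tfrac14E(w)-C\eps^3\|h\|_\psi^2.
\end{equation}

\smallskip
\textsc{Step 3:} \textit{The cost of the potential.}
Testing $\Delta h=Vh$ against $\varphi h$ yields
$$
\int\big(\varphi V-\tfrac12\Delta\varphi\big)h^2=\int\varphi|\nabla h|^2.
$$
By Lemma \ref{lem_interior}, both $|\nabla h|^2$ and $h^2$ oscillate by at most $C\rho^{1/2}\|h\|_\psi^2$ on $B_\rho$. The function $m\varphi-\eta V$ has integral zero and $L^1$-norm at most $8\pi\eps^2$. Therefore
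$$
\int Wh^2\leq\pi a\eps^2|\nabla h(0)|^2+C\rho^{1/2}\eps^2\|h\|_\psi^2.
$$
For the terms containing $w$ we use \eqref{eq_W_norms}, Lemma \ref{lem_interior}, and the Sobolev inequality $\|w\|_{L^4}^2\leq CE(w)$. This gives
\begin{align*}
2\Big|\int Whw\Big|&\leq C_\rho\eps^{3/2}\|h\|_\psi E(w)^{1/2}\leq\tfrac14E(w)+C_\rho\eps^3\|h\|_\psi^2,\\
\Big|\int Ww^2\Big|&\leq C_\rho\eps E(w).
\end{align*}
Finally, $\tilde u^2\geq\frac12h^2-w^2$ implies $\int\psi\tilde u^2\geq\frac12\|h\|_\psi^2-CE(w)$. Adding these estimates, we obtain
\begin{equation}\label{eq_cost}
\begin{split}
\int_{B_1}(V'-V)\tilde u^2\leq{}&\pi a\eps^2|\nabla h(0)|^2+\big(\tfrac14+C_\rho\eps\big)E(w)\\
&+\big(C\rho^{1/2}+C_\rho\eps-\tfrac12a\delta\big)\eps^2\|h\|_\psi^2.
\end{split}
\end{equation}

\smallskip
\textsc{Step 4:} \textit{Conclusion.}
The equation for $h$ and \eqref{eq_coercive} give
$$
E_{B_1}(\tilde u)-\int_{B_1}V\tilde u^2\geq E_{B_1}(h)-\int_{B_1}Vh^2+\tfrac34E(w).
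$$
Since $V'$ vanishes on $B_\eps$, we have $\int_{B_1\setminus B_\eps}V'u^2=\int_{B_1}V'\tilde u^2$. When we subtract \eqref{eq_cost} from \eqref{eq_gain}, the terms containing $|\nabla h(0)|^2$ cancel. It follows that the left hand side in (ii) exceeds the right hand side by at least
$$
\big(\tfrac14-C_\rho\eps\big)E(w)+\big(\tfrac12a\delta-C\rho^{1/2}-C_\rho\eps\big)\eps^2\|h\|_\psi^2.
$$
Choose $\rho$ with $C\rho^{1/2}\leq a\delta/4$, and then $\eps$ with $C_\rho\eps\leq a\delta/4$. Both choices depend only on $\delta$, and both brackets are then non-negative.
\end{proof}

\begin{cor}\label{cor_surgery}
Let $\omega$ be a potential on $(\Sigma,\cC)$, and suppose that $\omega=V\,dx\,dy$ with $0<\delta\leq V\leq1$ in some conformal disk. Let $\eps=\eps(\delta)$. Then there is a potential $\omega'$ on $(\Sigma_\eps,\cC_\eps)$, non-negative on $D_\eps$ and equal to $\omega$ outside a compact subset of $D_\eps$, such that
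$$
\ind(\omega')\leq\ind(\omega)\qquad\text{and}\qquad\int_{\Sigma_\eps}\omega'\geq\int_\Sigma\omega+a\delta\eps^2.
$$
\end{cor}

\begin{proof}
Let $\omega'$ be $\omega$ on $\Sigma\setminus B_1$, $V'dx\,dy$ on $B_1\setminus B_\eps$, and $0$ on $N_r$. It is smooth, and the bound on its mass is Proposition \ref{prop_local}(i). For $u\in W^{1,2}(\Sigma_\eps)$, let $Tu$ be $u$ on $\Sigma\setminus B_1$ and the solution $h$ from Proposition \ref{prop_local}(ii) on $B_1$. Then $T$ is linear and $Q_\omega(Tu)\leq Q_{\omega'}(u)$, so \eqref{eq_compare} applies.
\end{proof}

\section{Finding a good disk}\label{sec_disk}

A \emph{cylinder of length $L$} in $(\Sigma,\cC)$ is a conformal embedding of $\Sph^1\times(0,L)$, with the metric $d\theta^2+dt^2$ and $\theta\in\IR/2\pi\IZ$. It is \emph{essential} if its circles do not bound disks in $\Sigma$.

Given $0\leq t_0<t_1<t_2<t_3\leq L$, consider the function of $t$ that equals $1$ on $[t_1,t_2]$, vanishes outside $(t_0,t_3)$, and is affine in between. We extend it by zero to $\Sigma$ and call it a \emph{trapezoid}. If $\omega\geq0$, a trapezoid $u$ satisfies
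\begin{equation}\label{eq_trapezoid}
Q_\omega(u)\leq\frac{2\pi}{t_1-t_0}+\frac{2\pi}{t_3-t_2}-\int_{\Sph^1\times[t_1,t_2]}\omega.
\end{equation}
Trapezoids whose supports have disjoint interiors are orthogonal for $Q_\omega$. So at most $\ind(\omega)$ of them can have $Q_\omega<0$.

We need the following form of the thick-thin decomposition, which is proved in Appendix \ref{app_thin}. Here $\chi=\chi(\Sigma)$, and $\inj$ is the injectivity radius at a point.

\begin{lemma}\label{lem_thin}
There is a universal $\iota\in(0,1/2]$ such that every conformal class on $\Sigma$ contains a metric $g_0$ of constant curvature $-1$, $0$ or $1$ with the following properties. Up to finitely many closed geodesics, $\Sigma$ is the disjoint union of a set $K$ and essential cylinders $Z_1,\dots,Z_m$, where $m\leq6|\chi|+1$, and:
\begin{itemize}
\item[(i)] $\area(K,g_0)\leq2\pi|\chi|$, and $\inj\geq\iota$ on $K$;
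\item[(ii)] on each $Z_j$ we have $g_0=\varrho^2(d\theta^2+dt^2)$ with $\varrho\leq2\min\{\inj,1\}$;
\item[(iii)] if $\chi<0$ and $\sys(g_0)<\iota$, then some $Z_j$ has length at least $\iota/\sys(g_0)$;
\item[(iv)] if $\chi=0$, then $\inj\geq1/2$, $m=1$, and $\area(\Sigma,g_0)$ is at most the length of $Z_1$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem_spread}
There is a universal constant $C_1$ such that the following holds. Let $\omega\geq0$ be a potential with $\ind(\omega)\leq k$, where $k\geq1$, and let $s\in(0,1]$. Suppose that in every conformal disk $\omega=V\,dx\,dy$ with $V(0)\leq s^2$. Then
$$
\int_\Sigma\omega\leq C_1s\,(k+|\chi|).
$$
\end{lemma}

\begin{proof}
Take $g_0$ from Lemma \ref{lem_thin}. The geodesic disk of radius $R=\frac12\min\{\inj(p),1\}$ around a point $p$ is a conformal disk centered at $p$, and at its center $g_0\geq(R/2)^2|dz|^2$. The assumption therefore gives
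$$
\omega\leq Cs^2\min\{\inj,1\}^{-2}dA_{g_0}.
$$
By (i) we get $\int_K\omega\leq Cs^2|\chi|$. By (ii) we get $\omega\leq\frac{\sigma^2}{2\pi}\,d\theta\,dt$ on each $Z_j$, where $\sigma=Cs$.

Cut $Z_j$ along circles into consecutive pieces of mass $4\sigma$, leaving a remainder of smaller mass. Each piece has length at least $4/\sigma$. By \eqref{eq_trapezoid}, three consecutive pieces support a trapezoid with $Q_\omega\leq\pi\sigma-4\sigma<0$. Hence
$$
\sum_{j=1}^m\Big\lfloor\frac1{12\sigma}\int_{Z_j}\omega\Big\rfloor\leq k.
$$
So the cylinders have total mass at most $12\sigma(k+m)$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop_disk}
For every $b>0$ there is $\delta=\delta(b)>0$ with the following property. Let $\Phi\colon(\Sigma,\cC)\to\Sph^n$ be a harmonic map, with $n$ arbitrary, and let $k\geq1$. Suppose that $\omega=|\nabla\Phi|^2dA$ satisfies
$$
\ind(\omega)\leq k\qquad\text{and}\qquad\int_\Sigma\omega\geq b\,(k+|\chi|).
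$$
Then there is a conformal disk in which $\omega=V\,dx\,dy$ with $\delta\leq V\leq1$.
\end{prop}

\begin{proof}
Let $s=\min\{1,b/(2C_1)\}$. By Lemma \ref{lem_spread} there is a conformal disk with $V(0)>s^2$. We first obtain an upper bound by the usual point selection argument. Let $z_0$ maximize $(1-|z|)^2V(z)$ on $\overline B_1$, and let $d=1-|z_0|$. Then $d^2V(z_0)>s^2$, and $V(z)\leq4V(z_0)$ for $|z-z_0|\leq d/2$. Put
$$
\tau=\frac{s}{2\sqrt{V(z_0)}}\leq\frac d2,\qquad\tilde\Phi(z)=\Phi(z_0+\tau z),\qquad\tilde V=|\nabla\tilde\Phi|^2.
$$
On $\overline B_1$ we then have $\tilde V\leq s^2\leq1$, $\tilde V(0)=s^2/4$ and $\Delta\tilde\Phi=\tilde V\tilde\Phi$.

For each unit vector $e\in\IR^{n+1}$, Lemma \ref{lem_interior} applies to $h=e\cdot\tilde\Phi$, and $\|h\|_\psi\leq1$. Taking the supremum over $e$ for each of the two partial derivatives gives
$$
|\nabla\tilde\Phi(z)-\nabla\tilde\Phi(0)|\leq C|z|^{1/2}\qquad\text{on }B_{1/2},
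$$
with $C$ independent of $n$. Hence $\tilde V\geq s^2/16$ on $\overline B_{\tau'}$, where $\tau'=\min\{1/4,(s/4C)^2\}$. Rescaling $\overline B_{\tau'}$ to the unit disk proves the claim with $\delta=(\tau's)^2/16$.
\end{proof}

\section{Proofs of main results}\label{sec_proofs}

\subsection{Arbitrary metrics}

\begin{proof}[Proof of Theorem \ref{main_2}]
Let $\lambda=\lambda_k(\Sigma,g)$ and $\omega=\lambda\,dA_g$, so that $\ind(\omega)\leq k$ by \eqref{eq_minmax}. After shrinking, any conformal disk in $U$ satisfies $\delta\leq V\leq1$ for some $\delta>0$. Let $\omega'\geq0$ be given by Corollary \ref{cor_surgery}. It remains to make $\omega'$ positive.

Choose a smooth density $\nu\geq0$ with compact support in $D_\eps$ such that $\omega'+\nu>0$ on $\Sigma_\eps$. For $t>0$ let $g_t\in\cC_\eps$ be the metric with $\lambda\,dA_{g_t}=\omega'+t\nu$. It is smooth and agrees with $g$ outside $U$.

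Since $\ind(\omega')\leq k$, the form $Q_{\omega'}$ is non-negative on a subspace $P\subset W^{1,2}(\Sigma_\eps)$ of codimension at most $k$. By the Poincar\'e inequality there is a constant $A$, independent of $t$, with
$$
\int u^2\nu\leq A\Big(E(u)+\int u^2\omega'\Big)\leq2A\,E(u)\qquad\text{for all }u\in P.
$$
Thus $\lambda\int u^2dA_{g_t}\leq(1+2At)E(u)$ on $P$, and so $\lambda_k(\Sigma_\eps,g_t)\geq\lambda/(1+2At)$. We conclude that
$$
\lambda_k(\Sigma_\eps,g_t)\area(\Sigma_\eps,g_t)\geq\frac{\lambda\area(\Sigma,g)+a\delta\eps(\delta)^2}{1+2At}.
$$
For small $t$ the metric $g'=g_t$ has the required properties, with $c(\delta)=a\delta\eps(\delta)^2/2$.
\end{proof}

\subsection{The uniform gap}

\begin{proof}[Proof of Theorem \ref{main_1}]
We first claim that there is a universal $b>0$ with
\begin{equation}\label{eq_linear}
\Lambda_j(\Sigma)\geq2b\,(j+|\chi(\Sigma)|)\qquad\text{for all }\Sigma\text{ and all }j\geq1.
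\end{equation}
Theorem \ref{thm_ces} gives $\Lambda_j(\Sigma)\geq8\pi j$, and $\Lambda_j(\Sigma)\geq\Lambda_1(\Sigma)$. So it suffices to bound $\Lambda_1(\Sigma)$ below by a fixed multiple of $|\chi(\Sigma)|$ when $|\chi(\Sigma)|$ is large. For orientable surfaces this is Theorem \ref{thm_bm} combined with the Gauss--Bonnet theorem. A non-orientable surface is an orientable one with one or two cross caps attached, and by Theorem \ref{main_2} these do not decrease $\Lambda_1$. This proves \eqref{eq_linear}.

Let $\delta=\delta(b)$ be given by Proposition \ref{prop_disk}, and put
$$
c_0=a\delta\eps(\delta)^2.
$$
Fix $\Sigma$, $k$ and $\kappa\in(0,b)$. Choose a conformal class with $\Lambda_k(\Sigma,\cC)\geq\Lambda_k(\Sigma)-\kappa$. Let $j\in\{1,\dots,k\}$ be the largest index for which the assumption of Theorem \ref{thm_conf} holds. By Theorem \ref{thm_ces},
$$
\Lambda_k(\Sigma,\cC)=\Lambda_j(\Sigma,\cC)+8\pi(k-j).
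$$
Theorem \ref{thm_conf} provides a harmonic map whose potential $\omega=|\nabla\Phi|^2dA$ has index at most $j$ and mass $\Lambda_j(\Sigma,\cC)$. Using Theorem \ref{thm_ces} again, and then \eqref{eq_linear}, we get
$$
\int_\Sigma\omega\geq\Lambda_k(\Sigma)-8\pi(k-j)-\kappa\geq\Lambda_j(\Sigma)-\kappa\geq b\,(j+|\chi(\Sigma)|).
$$
By Proposition \ref{prop_disk} there is a conformal disk in which $\delta\leq V\leq1$. Corollary \ref{cor_surgery} and Lemma \ref{lem_gns} now give $\Lambda_j(\Sigma\#N)\geq\Lambda_j(\Sigma,\cC)+c_0$. Hence
$$
\Lambda_k(\Sigma\#N)\geq\Lambda_j(\Sigma\#N)+8\pi(k-j)\geq\Lambda_k(\Sigma,\cC)+c_0\geq\Lambda_k(\Sigma)+c_0-\kappa.
$$
Letting $\kappa\to0$ finishes the proof.
\end{proof}

\subsection{Degenerating conformal classes}

That pinching a curve leads to the supremum of a simpler topology is the basis of the reductions in \cite{P1,P2,MS1}. We need a version of this with uniform constants.

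\begin{prop}\label{prop_neck}
If $(\Sigma,\cC)$ contains an essential cylinder of length $L$, then for every $k\geq1$
$$
\Lambda_k(\Sigma,\cC)\leq\max\{\Lambda_k(\Sigma)-c_0,\ \Lambda_k^\flat(\Sigma)\}+\frac{Ck}L.
$$
\end{prop}

\begin{proof}
Let $g\in\cC$ and $\omega=\lambda_k(\Sigma,g)\,dA_g$. Divide the cylinder into $3(k+1)$ pieces of equal length $l$. They support $k+1$ trapezoids, at least one of which has $Q_\omega\geq0$. By \eqref{eq_trapezoid}, one of the pieces, say $Y$, has $\int_Y\omega\leq4\pi/l$.

Choose a smooth function $f\colon\Sigma\to[0,1]$ that equals $1$ outside $Y$, vanishes near the central circle of $Y$, and has $E(f)\leq C/l$. Cut $\Sigma$ along this circle and glue in two disks. This gives a closed, possibly disconnected surface $\hat\Sigma$, to which we extend the conformal class. The density
$$
\hat\omega=f^2\omega-f\Delta f\,dA
$$
vanishes near the cut, so it extends by zero to a potential on $\hat\Sigma$. For $u\in W^{1,2}(\hat\Sigma)$, the product $fu$ is a function on $\Sigma$, and \eqref{eq_product} gives $Q_\omega(fu)\leq Q_{\hat\omega}(u)$. Thus $\ind(\hat\omega)\leq k$ by \eqref{eq_compare}. Moreover,
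$$
\int_{\hat\Sigma}\hat\omega=\int_\Sigma f^2\omega-E(f)\geq\lambda_k(\Sigma,g)\area(\Sigma,g)-\frac{Ck}L.
$$
It remains to bound the mass of $\hat\omega$ from above.

If $\hat\Sigma$ is connected, then $\Sigma$ is $\hat\Sigma\#\IT^2$ or $\hat\Sigma\#\RP^2\#\RP^2$. Lemma \ref{lem_gns} and Theorem \ref{main_1} give $\int\hat\omega\leq\Lambda_k(\hat\Sigma)\leq\Lambda_k(\Sigma)-c_0$.

Otherwise $\hat\Sigma=\Sigma'\sqcup\Sigma''$ and $\Sigma\cong\Sigma'\#\Sigma''$. Neither summand is a sphere, because the cylinder is essential. The index is additive over components, so Lemma \ref{lem_gns} gives $\int\hat\omega\leq\Lambda_i(\Sigma')+\Lambda_j(\Sigma'')$ for some $i,j\geq0$ with $i+j=k$. If $i,j\geq1$, this is at most $\Lambda_k^\flat(\Sigma)$. If one of $i,j$ is zero, it is at most $\Lambda_k(\Sigma)-c_0$ by Theorem \ref{main_1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_3}]
We have $\Lambda_1^\flat(\Sigma)=0\leq\Lambda_1(\Sigma)-c_0$, since $c_0\leq1$. If $\sys(g_0)<\iota$, the claim follows from Proposition \ref{prop_neck} and Lemma \ref{lem_thin}(iii). If $\sys(g_0)\geq\iota$, it holds as soon as $C_0\geq c_0/\iota$.
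\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_exist}]
Choose conformal classes with $\Lambda_k(\Sigma,\cC_n)\to\Lambda_k(\Sigma)$. By the assumption and Proposition \ref{prop_neck}, the lengths of essential cylinders in $\cC_n$ are uniformly bounded for large $n$. So the constant curvature metrics $g_n\in\cC_n$ from Lemma \ref{lem_thin} have injectivity radius bounded below and area bounded above. By the Cheeger--Gromov compactness theorem \cite{petersen}, after pulling back by diffeomorphisms, a subsequence converges uniformly to a constant curvature metric $g_\infty$.

For every positive function $f$, the normalized eigenvalues of $fg_n$ and $fg_\infty$ then differ by a factor that tends to $1$, uniformly in $f$. Hence $\Lambda_k(\Sigma,[g_\infty])=\Lambda_k(\Sigma)$. If $k\geq2$, the decomposition $\Sigma\cong\Sigma\#\Sph^2$ shows that
$$
\Lambda_k(\Sigma,[g_\infty])>\Lambda_k^\flat(\Sigma)\geq\Lambda_{k-1}(\Sigma,[g_\infty])+8\pi.
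$$
In all cases, Theorem \ref{thm_conf} provides the maximizing metric.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem_gns}}\label{app_gns}

If $k=0$, the claim is the inequality $Q_\omega(1)\geq0$. So let $k\geq1$. We may assume that $\int\omega>0$. Fix $g\in\cC$ and write $\omega=V\,dA_g$. For $p>2$ consider
$$
J_p(f)=Q_\omega(f)+\frac2p\int_\Sigma|f|^p\,dA_g.
$$
This functional is coercive and weakly lower semicontinuous on $W^{1,2}(\Sigma)$, so it has a minimizer $f\geq0$. As $p\to\infty$ we have $J_p(1)\to-\int\omega<0$. Hence $f\not\equiv0$ for large $p$. It solves
$$
\Delta f-Vf+f^{p-1}=0,
$$
so it is positive and smooth by elliptic regularity and the strong maximum principle. Evaluating the equation at a maximum of $f$ gives $f\leq M_p:=(\max V)^{1/(p-2)}$, and $M_p\to1$.

Put $\omega_p=M_p^{-2}f^p\,dA_g$. By \eqref{eq_product},
$$
Q_\omega(M_p^{-1}fu)=M_p^{-2}\int_\Sigma\big(f^2|\nabla u|^2-f^pu^2\big)\,dA_g\leq Q_{\omega_p}(u).
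$$
So $\ind(\omega_p)\leq k$. By \eqref{eq_minmax}, $\omega_p$ is the area element of a metric in $\cC$ with $\lambda_k\geq1$, and thus $\int\omega_p\leq\Lambda_k(\Sigma,\cC)$. On the other hand, the equation gives $Q_\omega(f)=-\int f^p$, whence
$$
M_p^2\int_\Sigma\omega_p=\int_\Sigma f^p\,dA_g\geq-J_p(f)\geq-J_p(1).
$$
Letting $p\to\infty$ proves the lemma. \qed

\section{Proof of Lemma \ref{lem_thin}}\label{app_thin}

If $\chi>0$, take the round metric and $K=\Sigma$.

Let $\chi=0$, and take $K=\emptyset$. A flat torus is scaled to have systole $1$ and is cut along a shortest closed geodesic. A flat Klein bottle is the quotient of $\IR^2$ by the maps $(x,y)\mapsto(x+p,y)$ and $(x,y)\mapsto(-x,y+q)$, and we scale it so that $\min\{p,q\}=1$. We take $Z_1=\{0<y<q\}$ if $p=1$, and $Z_1=\{0<x<p/2\}$ otherwise. In all cases $\inj\geq1/2$, and $Z_1$ is an essential flat cylinder of circumference $1$ or $2$. So $\varrho\leq1/\pi$, which gives (ii) and (iv).

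Let $\chi<0$, and let $g_0$ be hyperbolic. We use the thick-thin decomposition \cite[Section 4.5]{thurston}. For a universal $\iota\in(0,1/2]$, each component of $\{\inj<\iota\}$ is a tube of constant width around a simple closed geodesic, its core. The tube is an annulus or a M\"obius band, and the shortest geodesic loop at any of its points is a power of the core. Let $K=\{\inj\geq\iota\}$. Then (i) follows from the Gauss--Bonnet theorem.

Cutting $\Sigma$ along the cores gives pieces of Euler characteristic $\chi_i\leq-1$, each with at most $2-\chi_i\leq3|\chi_i|$ boundary circles. So there are at most $3|\chi|$ tubes. Let the $Z_j$ be the components of the tubes with their cores removed. There are at most $6|\chi|$ of them, and they are essential.

Consider one $Z_j$, and let $l$ be the length of the corresponding core. Put $l'=l$ if the core is two-sided and $l'=2l$ if it is one-sided. In terms of the distance $s\in(0,s_0)$ to the core,
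$$
g_0=ds^2+\varrho^2d\theta^2=\varrho^2(d\theta^2+dt^2),\qquad\varrho=\frac{l'\cosh s}{2\pi},\qquad dt=\frac{ds}\varrho.
$$
A translation or glide reflection of the hyperbolic plane with translation length at least $l$ moves a point at distance $s$ from its axis by a distance $d$ with $\sinh(d/2)\geq\sinh(l/2)\cosh s$. Since $\inj<1$ on $Z_j$, we obtain
$$
2\inj\geq\sinh(\inj)\geq\tfrac14\,l'\cosh s\geq\varrho,
$$
which is (ii).

Finally, if $\sys(g_0)<\iota$, then a shortest closed geodesic is a core, with $l=\sys(g_0)$. At distance $s<\iota/2$ from it we have $\inj\leq s+l/2<\iota$, so $s_0\geq\iota/2$. An adjacent cylinder therefore has length at least
$$
\int_0^{\iota/2}\frac{2\pi\,ds}{2l\cosh s}\geq\frac\iota l.
$$
This proves (iii). \qed

\end{document}
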